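\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\fN}{{\mathfrak N}}

\title{Hilbert's tenth problem over anticyclotomic $\bbZ_p$-extensions is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
For every imaginary quadratic field $K$ and every prime $p$, we prove that no algorithm decides whether a polynomial equation has a solution in the anticyclotomic $\bbZ_p$-extension of $K$.
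\end{abstract}

\section{Introduction}

This paper is devoted to the following result:
\begin{theorem}\label{thm_main}
Let $K$ be an imaginary quadratic field, let $p$ be a prime, and let $L$ be the anticyclotomic $\bbZ_p$-extension of $K$. Then no algorithm decides whether a polynomial with integer coefficients has a zero in $L$. The same holds with $L$ replaced by any subring whose field of fractions has infinite degree over $\bbQ$.
\end{theorem}
Here $L$ is the unique extension of $K$ with group $\Gamma \cong \bbZ_p$ which is Galois over $\bbQ$, with complex conjugation acting on $\Gamma$ by inversion. The number of variables is part of the input.

The original problem, over $\bbZ$, was shown to be undecidable by Davis, Putnam, Robinson and Matiyasevich \cite{Mat70}. Over $\bbQ$ a negative solution was given recently by OpenAI \cite{OAI}. Bhargava and Burungale then proved that $\bbZ$ is Diophantine in $\bbQ$, in every totally real number field, and, using the announced proof of the $abc$ conjecture, in every number field \cite{BBa}, \cite{BBb}. These arguments depend on height bounds over a fixed number field, and do not apply as they stand to an infinite tower.

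Infinite algebraic extensions of $\bbQ$ can behave in either way. The field of all totally real numbers is decidable \cite{FHV}, while undecidable examples can be manufactured by adjoining the square roots of a non-recursive set of primes. For the towers of Iwasawa theory, the literature contains results of two kinds. Videla and Shlapentokh proved that the full first-order theories of cyclotomic towers are undecidable \cite{Vid}, \cite{Shl}. Hilbert's problem itself has been treated for rings of integers and certain rings of $S$-integers; see \cite{MRS}. We have found no result in the literature on Hilbert's problem for a $\bbZ_p$-extension as a field.

Our proof is unconditional. It uses neither height bounds nor the results above. A prime $q \neq p$ which is inert in $K$ splits completely in $L/K$, so the places of $L$ above $q$ form a copy of $\bbZ_p$. We show that two independent translations of this space can be described by polynomial equations, and this lets us encode a tiling problem. The translations are Frobenius elements at split primes $\ell$, which act by a polynomial modulo $\ell$. An elliptic curve $E$ carries this information from $\ell$ to $q$. Up to a finite error, the class of a point in $E(L)/\ell E(L)$ can be read off modulo $\ell^2$, and these classes realize every locally constant $\bbF_\ell$-valued function on the places above $q$. We prove both facts using Heegner points, so the method does not cover the cyclotomic $\bbZ_p$-extension.

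\section{The proof}

Let $D$ be the discriminant of $K$, let $\cO_n = \bbZ + p^n \cO_K$, and let $H_n$ be the ring class field of $\cO_n$. We put $H = \bigcup_n H_n$ and $G = \Gal(H/K)$. The torsion subgroup $G_0 \subset G$ is finite, and $L = H^{G_0}$. We write $L_m$ for the subfield of $L$ of degree $p^m$ over $K$. For large $n$ the group $\Gal(H/H_{n-1})$ is isomorphic to $\bbZ_p$. It follows that, for large $n$, we have $L \cap H_n = L_m$ with $m - n$ constant, that $\Gal(H_n/L_m) = G_0$, and that $\Gal(H_n/H_{n-1}) \cong \Gal(L_m/L_{m-1})$.

If $\fa$ is a fractional ideal of $K$ prime to $p$, we write $\sigma_\fa \in G$ for its Artin symbol. It is trivial if $\fa$ is generated by a rational number. These symbols form a subgroup $G^{\mathrm{rat}} \subset G$. We will use the implication
\begin{equation}\label{eqn_torsion}
\sigma_\fa \in G_0 \ \Longrightarrow\ \fa = \overline{\fa}.
\end{equation}
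Indeed, if $\sigma_\fa^k = 1$ with $k \geq 1$, then for every $n$ the ideal $\fa^k$ has a generator in $\cO_n \otimes \bbZ_{(p)}$. It has only finitely many generators, so one of them is rational.

A subset of $L^k$ is \emph{Diophantine} if it is a projection of the set of $L$-solutions of a finite system of polynomial equations over $L$. Finite unions and intersections of Diophantine sets are Diophantine.

Our source of undecidability is the following. Let $\Sigma$ be a finite alphabet and let $\#$ be a further symbol. A \emph{picture} is a non-empty finite rectangular array of letters of $\Sigma$, surrounded by a frame of $\#$'s of width one.
\begin{theorem}\label{thm_pictures}
No algorithm decides, given $\Sigma$ and a set $\Theta$ of $2 \times 2$ arrays over $\Sigma \cup \{\#\}$, whether there is a picture all of whose $2 \times 2$ blocks lie in $\Theta$.
\end{theorem}
\begin{proof}
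This is the emptiness problem for local picture languages \cite{GR}. One arranges that the pictures are the space-time diagrams of the halting computations of a Turing machine.
\end{proof}

We fix distinct primes $\ell_1, \ell_2, q$ not dividing $2Dp$, with $\ell_i \cO_K = \fl_i \overline{\fl}_i$ split and $q$ inert in $K$. Further conditions will be imposed below. Let $\gamma_i \in \Gamma$ be the image of $\sigma_{\fl_i}$. By (\ref{eqn_torsion}), $\gamma_1$ and $\gamma_2$ generate a free abelian group of rank 2. In particular, $L$ has only finitely many places above $\ell_1 \ell_2$. The profinite set $\Omega$ of places of $L$ above $q$ is a $\Gamma$-torsor, and each of these places has residue field $\cO_K/q = \bbF_{q^2}$. Let $R$ be the ring of elements of $L$ which are integral at all places above $\kappa = q \ell_1 \ell_2$.

The next lemma adapts a construction of Poonen and Dittmann \cite{Poo}, \cite{Dit}.
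\begin{lemma}\label{lem_ring}
The ring $R$ is Diophantine.
\end{lemma}
\begin{proof}
Choose an odd prime $e \neq p$ and a central division algebra $\mathcal{B}$ of degree $e$ over $K$, ramified exactly at the five primes above $\kappa$. Choose a monic polynomial $f = X^e - aX^{e-1} + \dots - 1$ in $\cO_K[X]$ which is irreducible modulo each of them. This is possible because a degree $e$ extension of a finite field contains elements of norm 1 outside the ground field. We claim that $x \in L$ lies in $R$ if and only if some $z \in \mathcal{B} \otimes_K L$ has reduced norm 1 and reduced trace $a + \kappa x^2$.

The local degrees of $L_m/K$ are prime to $e$, so $\mathcal{B} \otimes_K L_m$ is a division algebra at each place above $\kappa$. If $z$ exists, it is therefore integral at these places, and $\kappa x^2 \in R$. Since $\kappa$ is a uniformizer at each of them, $x \in R$. Conversely, if $x \in R \cap L_m$, then $f - \kappa x^2 X^{e-1}$ is irreducible modulo each place of $L_m$ above $\kappa$. It defines a degree $e$ extension of $L_m$ which splits $\mathcal{B} \otimes_K L_m$, hence embeds in it. We take $z$ to be the image of $X$.
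\end{proof}

The ring $R/qR$ is the ring $C(\Omega, \bbF_{q^2})$ of locally constant functions on $\Omega$. Call a condition on a tuple in $R^k$ \emph{pointwise} if it asks that the residue at every $w \in \Omega$ lie in a given subset of $\bbF_{q^2}^k$. Every such subset is the zero set of a polynomial, so pointwise conditions are Diophantine. We represent a clopen set $U \subset \Omega$ by any element of $R$ which reduces to its indicator function $1_U$. A relation between clopen sets is called Diophantine if the corresponding relation between representatives is. Thus all Boolean relations are Diophantine.

\begin{lemma}\label{lem_criterion}
Suppose that for $i = 1, 2$ the relation $V = \gamma_i U$ between clopen subsets of $\Omega$ is Diophantine. Then Theorem \ref{thm_main} holds.
\end{lemma}
\begin{proof}
Let $\Sigma$ and $\Theta$ be given. Delete from $\Theta$ the arrays with exactly three letters of $\Sigma$, and those with exactly two letters placed diagonally. Add the array consisting only of $\#$'s. None of these arrays occurs in a picture, so the answer to the problem is unchanged. Fix a prime $e \neq p$. We claim that there is a picture with blocks in $\Theta$ if and only if there are locally constant functions $c : \Omega \to \Sigma \cup \{\#\}$ and $b : \Omega \to \bbZ/e\bbZ$ such that, for every $w \in \Omega$:
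\begin{enumerate}
\item The array $(c(\gamma_1^i \gamma_2^j w))_{0 \leq i, j \leq 1}$ lies in $\Theta$.
\item We have $b(\gamma_1 w) = b(w) + 1$ unless $w$ is a \emph{corner}, meaning that $c(w) \neq \#$ and $c(\gamma_1^{-1} w) = c(\gamma_2^{-1} w) = \#$.
\end{enumerate}

Suppose that $c$ and $b$ exist. They are invariant under some $\Gamma^{p^m}$. As $e \nmid p^m$, condition 2 forces the existence of a corner $w$. The array $c(i,j) = c(\gamma_1^i \gamma_2^j w)$ on $\bbZ^2$ is periodic in both directions, so there are least positive integers $I, J$ with $c(I, 0) = c(0, J) = \#$. No block contains exactly three letters. By induction, the rectangle $[0, I) \times [0, J)$ is filled with letters, and the cells adjacent to its four sides contain $\#$. The four remaining cells of the frame contain $\#$ because diagonal blocks were excluded. We have found a picture.

Conversely, suppose given a picture with letters in $[0, I) \times [0, J)$. The closure of $\gamma_1^\bbZ$ is open in $\Gamma$, so it has finitely many orbits in $\Omega$, all uncountable. Choose one point $w_k$ from each, in such a way that the $w_k$ lie in distinct orbits of $\gamma_1^\bbZ \gamma_2^\bbZ$. For large $m$, the points $\gamma_1^i \gamma_2^j w_k$ with $-1 \leq i \leq I$ and $-1 \leq j \leq J$ are distinct in $\Omega/\Gamma^{p^m}$. Define $c$ on this quotient by placing a copy of the picture at each $w_k$, and $\#$ elsewhere. Then condition 1 holds, and every $\gamma_1$-cycle contains a corner. To satisfy condition 2, let $b(w)$ be the class of the least $i \geq 1$ such that $\gamma_1^{-i} w$ is a corner. This proves the claim.

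Conditions 1 and 2 are Boolean relations between translates of the fibres of $c$ and $b$. We can therefore compute from $(\Sigma, \Theta)$ a system of equations which is soluble in $L$ if and only if a picture exists. The system is built from finitely many fixed Diophantine definitions, so its coefficients lie in a fixed number field $\bbQ(\alpha) \subset L$. Since $L/\bbQ$ is Galois, replacing $\alpha$ by an unknown root of its minimal polynomial does not affect solubility. The form $X^2 - qY^2$, which is anisotropic over $L$, now combines the system into one equation over $\bbZ$. Theorem \ref{thm_pictures} gives the first assertion of Theorem \ref{thm_main}.

Let $S \subset L$ be a subring whose fraction field $F$ has infinite degree. Then $FK = L$, so $L$ is $F$ or $F \oplus F\sqrt{D}$, and the problem over $L$ reduces to the problem over $F$. To pass to $S$ we clear denominators, expressing their non-vanishing by a standard device. Choose distinct primes $a, a' \equiv 1 \bmod 8$, unramified in $L$, which are squares modulo each other. The polynomial $g = (X^2 - a)(X^2 - a')(X^2 - aa')$ has a root modulo every positive integer and no root in $L$. Every non-zero element of $S$ divides a positive integer. Hence $x \in S$ is non-zero if and only if $xy = g(z)$ is soluble in $S$.
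\end{proof}

To verify the hypothesis of Lemma \ref{lem_criterion} we need an elliptic curve, which can be written down explicitly:
\begin{proposition}
There is an elliptic curve $E$ over $\bbQ$, without complex multiplication, whose conductor $N$ is prime to $p$ and divisible only by primes which split in $K$.
\end{proposition}
\begin{proof}
Choose a positive integer $u \equiv 9 \bmod 16$ divisible by every odd prime factor of $Dp$. Then $v = (u^2 - 1)/16$ is odd and prime to $u$. Put
\[ s = v^2 - 4Du^2, \qquad t = u^2 + 64 s = (8v+1)^2 - 256 D u^2. \]
These integers are prime to $2u$, hence to $Dp$, and $D$ is a square modulo each of their prime factors. The curve
\[ E : y^2 + xy = x^3 + \tfrac{u-1}{4} x^2 - s x \]
has discriminant $s^2 t$. Its invariant $c_4 = u^2 + 48 s$ is prime to $s > 1$, so its $j$-invariant is not an integer.
\end{proof}

By \cite{BCDT} there is a modular parametrization $\pi : X_0(N) \to E$ over $\bbQ$ with $\pi(\infty) = 0$. It is \'etale at the cusp $\infty$. We now specify our primes, using the Chebotarev density theorem. We take $\ell_1, \ell_2$ to be split in $K$ and inert in the maximal real subfield of $\bbQ(\mu_{p^3})$, so that
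\begin{equation}\label{eqn_generate}
\ell_i \text{ and } {-1} \text{ generate } (\bbZ/p^m\bbZ)^\times \text{ for all } m.
\end{equation}
We take them so large that they do not divide $6Dpst \cdot \deg \pi \cdot |(\bbZ/N\bbZ)^\times|$, and that $\pi$ is \'etale at $\infty$ modulo $\ell_i$. We then take $q \nmid 6Dpst\ell_1\ell_2$ with Frobenius equal to complex conjugation in $K(E[\ell_1\ell_2])$. Thus $q$ is inert in $K$, and $\ell_1\ell_2$ divides $|E(\bbF_q)|$.

Let $A \subset E(L)$ be the subgroup of points which reduce to $0$ at every place above $\ell_1\ell_2$. From now on we fix $i \in \{1, 2\}$ and write $\ell, \fl, \gamma$ for $\ell_i, \fl_i, \gamma_i$. The invariants and coinvariants of Frobenius on $E(\bbF_{q^2})$ have the same order, so there is a non-zero Frobenius-invariant homomorphism $\epsilon : E(\bbF_{q^2}) \to \bbF_\ell$. Let $T = -x/y$ be the parameter of the formal group of $E$. We define homomorphisms
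\begin{align*}
\lambda &: A \to R/\ell R, & \lambda(P) &= T(P)/\ell \bmod \ell, \\
\rho &: E(L) \to C(\Omega, \bbF_\ell), & \rho(P)(w) &= \epsilon(P \bmod w).
\end{align*}
Both commute with $\Gal(L/\bbQ)$. Theorem \ref{thm_main} will follow from this statement about them:
\begin{theorem}\label{thm_points}
There is an open subgroup $\Gamma' \subset \Gamma$ with the following properties:
\begin{enumerate}
\item $\Gamma'$ acts trivially on the kernel of $\lambda : A/\ell A \to R/\ell R$.
\item $C(\Omega, \bbF_\ell) = \rho(A) + C(\Omega, \bbF_\ell)^{\Gamma'}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm_main}, assuming Theorem \ref{thm_points}]
For clopen sets $U, V \subset \Omega$, let $\mathcal{S}(U, V)$ be the assertion that there are $P, Q \in A$ such that $\lambda(Q) = \gamma \lambda(P)$ and the functions $1_U - \rho(P)$ and $1_V - \rho(Q)$ are $\Gamma'$-invariant.

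We check that this relation is Diophantine. As $R$ is an increasing union of principal ideal domains, each point $P \in E(L)$ has projective coordinates $X, Y, Z \in R$ generating the unit ideal. It lies in $A$ if and only if $X, Z \in \ell_1\ell_2 R$. In that case $\xi \in R$ represents $\lambda(P)$ if and only if $X + \ell Y \xi \in \ell^2 R$. The Frobenius elements at $\fl$ and $\overline{\fl}$ are $\gamma$ and $\gamma^{-1}$, so for $\xi, \eta \in R$ we have
\[ \eta \equiv \gamma \xi \bmod \ell R \iff \eta \equiv \xi^\ell \bmod \fl R \ \text{ and } \ \xi \equiv \eta^\ell \bmod \overline{\fl} R. \]
Finally, there are only finitely many $\Gamma'$-invariant functions $f$. For each of them, the condition $1_U - \rho(P) = f$ is pointwise in $X, Y, Z$, the representative of $U$, and fixed representatives of the $\Gamma'$-orbits.

By the first part of Theorem \ref{thm_points}, $\lambda(Q) = \gamma\lambda(P)$ implies that $\rho(Q) - \gamma\rho(P)$ is $\Gamma'$-invariant. By the second, we can always find $P \in A$ with $1_U - \rho(P)$ invariant, and then take $Q = \gamma P$. Hence $\mathcal{S}(U, V)$ holds if and only if $h = 1_V - 1_{\gamma U}$ is $\Gamma'$-invariant.

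Fix a clopen set $W$ such that both $W$ and its complement meet every $\Gamma'$-orbit. The assertions $\mathcal{S}(U, V)$ and $\mathcal{S}(U \cap W, V \cap \gamma W)$ together say that $h$ and $h \cdot 1_{\gamma W}$ are both $\Gamma'$-invariant. This happens exactly when $h = 0$. So the relation $V = \gamma U$ is Diophantine, and Lemma \ref{lem_criterion} applies.
\end{proof}

We now introduce Heegner points. A pair of lattices $\Lambda \subset \Lambda'$ in $K$ with cyclic quotient of order $B$ defines a point of $Y_0(B)$. Our lattices will be $\cO_K$-stable away from $p$. For $\fa$ prime to $p$, we write $\fa\Lambda$ for the lattice obtained by multiplying by $\fa$ away from $p$. Choose an ideal $\fN$ with $\cO_K/\fN \cong \bbZ/N\bbZ$, and let
\[ x_n = (\cO_n \subset \fN^{-1}\cO_n) \in Y_0(N)(H_n). \]
By the theory of complex multiplication, $\sigma_\fa$ acts on such pairs through multiplication by $\fa^{-1}$. The group $\Gal(H/H_{n-1})$ acts through multiplication at $p$ by the units of $\cO_{n-1} \otimes \bbZ_p$.

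Let $r \nmid 2NDp$ be a prime. Fix a place of $\overline{\bbQ}$ above $r$, with residue field $k$, and denote reduction at this place by a bar. For $B$ prime to $r$, let $Y(B) \subset Y_0(B)(k)$ be the supersingular locus if $r$ is inert in $K$, and the ordinary locus if $r$ is split.
\begin{proposition}\label{prop_cm}
Let $\phi$ be a non-constant function on $Y(N)$ with values in a field of odd characteristic. If $r$ is split, suppose that $\phi$ is a regular function $Y(N) \to k$. Then for every sufficiently large $n$ there are $\sigma \in G$ and $z \in \Gal(H/H_{n-1})$ such that
\[ \sum_{g \in G_0} \phi(\overline{g \sigma z x_n}) \neq \sum_{g \in G_0} \phi(\overline{g \sigma x_n}). \]
\end{proposition}
The argument in the inert case follows Cornut and Vatsal \cite{Cor}, \cite{Vat}. The split case rests on a density statement of the kind introduced by Chai and Hida \cite{Hid}. We prove the version we need by a monodromy argument similar to that of Edixhoven and Richard \cite{ER}.
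\begin{proof}
We first absorb the group $G_1 = G_0 \cap G^{\mathrm{rat}}$ into the level. By (\ref{eqn_torsion}), it is an elementary abelian 2-group, with a basis consisting of the symbols of certain ramified primes not dividing $p$. Let $\fM$ be the product of these primes and let $M$ be its norm.

Let $\psi$ be a function on some $Y(B)$ satisfying the hypotheses made on $\phi$, and let $d \nmid Br$ be a prime. View the points of $Y(Bd)$ and $Y(Bd^2)$ as cyclic isogenies $y \to y'$ between points of $Y(B)$. We claim that the function $\psi(y) + \psi(y')$ on $Y(Bd)$ and the function $\psi(y') - \psi(y)$ on $Y(Bd^2)$ are both non-constant. If the second is constant then it is zero, since passing to the dual isogeny changes its sign. So if either is constant, $\psi$ takes equal values at any two points joined by an even number of $d$-isogenies. Any two supersingular points are joined in this way, by strong approximation. An ordinary point is joined in this way to infinitely many others, and the ordinary locus is an irreducible curve. In both cases $\psi$ would be constant, which proves the claim.

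Starting from $\phi$, apply the first construction for each prime dividing $M$, and then the second with $d = p$. We obtain a non-constant function $\Phi$ on $Y(B)$, where now $B = NMp^2$. Choose $z \in \Gal(H/H_{n-1})$ which is non-trivial on $H_n$. It carries $\cO_n$ to a different lattice $\Lambda_n$ of index $p$ in $\cO_{n-1}$. Then $p^{-1}\Lambda_n/\cO_n$ is cyclic of order $p^2$, and we have a point
\[ x_n' = (\cO_n \subset p^{-1} (\fN\fM)^{-1} \Lambda_n) \in Y_0(B)(H_n). \]
Its images under the degeneracy maps used to define $\Phi$ are the points $g x_n$ and $g z x_n$ with $g \in G_1$. If $\cT$ is a set of representatives for $G_0/G_1$, the difference of the two sums in the proposition is therefore
\begin{equation}\label{eqn_sum}
\sum_{\tau \in \cT} \Phi(\overline{\tau\sigma x_n'}).
\end{equation}
The elements of $\cT$ are pairwise distinct modulo $G^{\mathrm{rat}}$.

Suppose that $r$ is inert. We use the following theorem of Cornut and Vatsal \cite[Corollary 2.10, Theorem 3.5]{CV}. Let $\cT$ be a finite set of elements pairwise distinct modulo $G^{\mathrm{rat}}$, and consider a set of CM points of $Y_0(B)$ whose lattices agree away from $p$. Then for all but finitely many $x$ in this set, the map $\sigma \mapsto (\overline{\tau\sigma x})_{\tau}$ is onto $Y(B)^\cT$. (There is no condition on connected components, because $Y_0(B)$ is geometrically connected.) This applies to the points $x_n'$. As $\Phi$ is non-constant, the sum (\ref{eqn_sum}) is non-zero for some $\sigma$ once $n$ is large.

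Suppose now that $r$ is split. Let $E_n = \bbC/\cO_n$, and let $\Xi_n \subset k^\cT$ be the set of tuples $(j(\overline{\tau\sigma E_n}))_\tau$ with $\sigma \in G$. We will show that $\bigcup_{n \in \mathcal{N}} \Xi_n$ is Zariski dense for every infinite set $\mathcal{N}$. The corresponding tuples $(\overline{\tau\sigma x_n'})_\tau$ are then dense in the irreducible variety $Y(B)^\cT$, so (\ref{eqn_sum}) cannot vanish on all of them, and the proposition follows. Recall that $\sigma E_n$ is the canonical lift of its reduction. In particular, reduction is bijective on homomorphisms between these curves.

After removing finitely many elements of $\mathcal{N}$, we may assume that the closure $Z$ of the union does not change if finitely many more are removed. Let $V$ be an irreducible component of $Z$. Every non-empty open subset of $V$ meets $\Xi_n$ for infinitely many $n$. The curves occurring in $\Xi_n$ have endomorphism ring $\cO_n$, so the coordinates $j_\tau \in k(V)$ are non-constant. Choose elliptic curves $\mathcal{E}_\tau$ over $k(V)$ with these $j$-invariants.

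We claim that the $\mathcal{E}_\tau$ are pairwise geometrically non-isogenous. An isogeny $\mathcal{E}_\tau \to \mathcal{E}_{\tau'}$ of degree $d$ specializes and lifts, for infinitely many $n$, to an isogeny $E_n \to gE_n$ of degree $d$, where $g = \tau'\tau^{-1}$. So the class of $g$ in $\Pic(\cO_n)$ contains an invertible ideal $\fa \subset \cO_n$ of index $d$. Write a generator of $\fa \otimes \bbZ_p$ as $b + p^n \beta$, with $b \in \bbZ_p$ and $\beta \in \cO_K \otimes \bbZ_p$. If $2n > v_p(d)$, then $a = v_p(b)$ is less than $n$. The generator is then $p^a$ times a unit of $\cO_{n-a} \otimes \bbZ_p$, and $2a = v_p(d)$. Hence $g$ agrees on $H_{n-a}$ with $\sigma_\fb$, where $\fb$ is the prime-to-$p$ part of $\fa$. There are finitely many possibilities for $\fb$, so $g \in G^{\mathrm{rat}}$ and $\tau = \tau'$.

Let $\nu \nmid pr$ be a prime which splits in $K$. We claim next that the absolute Galois group of $k(V)$ acts on the $\nu$-adic Tate modules of the $\mathcal{E}_\tau$ through an open subgroup of $\SL_2(\bbZ_\nu)^\cT$. Its image in each factor is open \cite{Igu}. If the claim fails, then Goursat's lemma for Lie algebras shows that two of the rational Tate modules become isomorphic over a finite extension of $k(V)$. Write this extension as $F_0 k$, where $F_0$ is a finitely generated field over which both curves are defined. The homomorphisms between the two modules over $F_0 k$ form a line. The Galois group of $F_0$ acts on it by a character, whose square is trivial because the two determinants agree. Tate's isogeny conjecture holds over finitely generated fields of odd characteristic \cite{Zar}, so the two curves are geometrically isogenous. This is a contradiction.

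The image therefore contains the principal congruence subgroup of some level $\nu^a$, with $a \geq 1$. Let $h > a$. Acting by the $h^{\text{th}}$ power of the symbol of a prime above $\nu$, we see that every point of $\Xi_n$ is related to a point of $\Xi_n$ by cyclic isogenies of degree $\nu^h$ in all coordinates. The modular correspondences are finite, so the generic point $(j_\tau)_\tau$ of $V$ is related in the same way to a point of $Z(\overline{k(V)})$. The Galois conjugates of this point lie in $Z$. As $\mathrm{End}(\mathcal{E}_\tau) = \bbZ$ geometrically, distinct cyclic subgroups of $\mathcal{E}_\tau$ have non-isomorphic quotients. The conjugates thus include a product $\prod_\tau S_\tau$ of sets of size $\nu^{h-a}$. Since $h$ is arbitrary, no non-zero polynomial vanishes on $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_points}]
Since $\ell \neq p$, any discrete $\Gamma$-module $X$ has a decomposition
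\[ X \otimes \bbZ_{(\ell)} = \bigoplus_{m \geq 0} X_{(m)}. \]
Here $X_{(m)}$ consists of the elements fixed by $\Gamma^{p^m}$ and, if $m \geq 1$, killed by the trace of $\Gamma^{p^{m-1}}/\Gamma^{p^m}$. The functors $X \mapsto X_{(m)}$ are exact. It suffices to show, for all large $m$, that $\lambda$ is injective on $(A/\ell A)_{(m)}$ and that $\rho$ maps this module onto $C(\Omega, \bbF_\ell)_{(m)}$.

Put $d_m = p^m - p^{m-1}$. Let $X = X_{(m)}$ be a non-zero $\bbF_\ell[\Gal(L/\bbQ)]$-module. The set of characters of $\Gamma$ occurring in $X \otimes \overline{\bbF}_\ell$ is stable under inversion and $\ell^{\text{th}}$ powers. By (\ref{eqn_generate}), it contains every character of order $p^m$, so $\dim X \geq d_m$. Any such module of dimension $d_m$ is therefore irreducible; one example is $C(\Omega, \bbF_\ell)_{(m)}$. So we need only show that, for large $m$, the module $(A/\ell A)_{(m)}$ has dimension $d_m$ and neither $\rho$ nor $\lambda$ vanishes on it.

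The group $E(L)/A$ embeds in the product of the reductions of $E$ at the finitely many places above $\ell_1\ell_2$. It is thus a torsion group in which the elements killed by $\ell$ form a finite subgroup. The same is true of $E(L)^{\mathrm{tors}}$. An open subgroup of $\Gamma$ acts trivially on these two finite groups. Hence for large $m$ we have $A_{(m)} = E(L)_{(m)}$, and this is a free $\bbZ_{(\ell)}$-module of finite rank. Choose $n$ with $L \cap H_n = L_m$, and put
\[ y_n = \sum_{g \in G_0} g\pi(x_n) \in E(L_m). \]

We first treat $\rho$. The supersingular points of $X_0(N)$ modulo $q$ are defined over $\bbF_{q^2}$, and we claim that $\epsilon \circ \pi$ is non-constant on them. The homomorphism $\epsilon \circ \pi_* : J_0(N)(\bbF_{q^2}) \to \bbF_\ell$ is non-zero, as $\ell \nmid \deg \pi$. If it killed all differences of supersingular points, class field theory would give an unramified cyclic cover of degree $\ell$ in which all of these points split completely. The cover would remain connected over the modular curve of full level $N$, because $\ell \nmid N \cdot |(\bbZ/N\bbZ)^\times|$. Ihara proved that this curve has no such cover \cite{Iha}, so the claim holds.

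By Proposition \ref{prop_cm} with $r = q$, the function $\rho(y_n)$ is not fixed by $\Gal(L_m/L_{m-1})$ when $m$ is large. So $\rho$ does not kill the component of $y_n$ in $A_{(m)}$. In particular, that component has infinite order. The complex characters $\chi$ of $\Gamma$ of order $p^m$ are conjugate over $\bbQ$, so $\pi(x_n)$ has non-zero $\chi$-component for each of them. Kolyvagin's theorem, in the form proved in \cite{BD} and \cite[Theorem 3.2]{Nek}, says that the $\chi$-eigenspace of $E(H_n) \otimes \bbC$ has dimension 1 whenever the $\chi$-component of $\pi(x_n)$ is non-zero. Hence $A_{(m)}$ has rank $d_m$.

We finally treat $\lambda$, using a function which occurs in \cite{BDP}; see \cite{Bur} for a closely related non-vanishing theorem. Let $\mathcal{X}$ be the ordinary locus, cusps included, in the formal completion of $X_0(N)$ over $\bbZ_\ell$. Let $F : \mathcal{X} \to \mathcal{X}$ be the lift of Frobenius given by dividing by the canonical subgroup, and let $a_\ell$ be the trace of Frobenius of $E$ at $\ell$. The morphism
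\[ \Psi = \pi \circ F^2 - a_\ell \, \pi \circ F + \ell \, \pi : \mathcal{X} \to E \]
is zero modulo $\ell$. Therefore $\phi = (T \circ \Psi)/\ell \bmod \ell$ is a regular function on the ordinary locus in characteristic $\ell$. At $\infty$, the map $F$ raises the Tate parameter to the $\ell^{\text{th}}$ power, so $d\Psi = \ell \, d\pi$ there. Since $\pi$ is \'etale at $\infty$ modulo $\ell$, the function $\phi$ is non-constant.

Fix a place $w$ of $\overline{\bbQ}$ above $\fl$. Every $G$-conjugate $x$ of $x_n$ is a canonical lift at $w$, so $F(x) = \sigma_\fl x$. Let $A' \subset E(L)$ be the group of points which reduce to $0$ at all places above $\fl$. The formula for $\lambda$ defines a $\Gamma$-equivariant homomorphism $\lambda' : A' \to R/\fl R$. The point $P_n = (\gamma^2 - a_\ell \gamma + \ell) y_n$ lies in $A'$. For $\sigma \in G$ we have $\sigma P_n = \sum_{g \in G_0} \Psi(g\sigma x_n)$, and hence
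\[ \lambda'(\sigma P_n) \bmod w = \sum_{g \in G_0} \phi(\overline{g\sigma x_n}). \]
By Proposition \ref{prop_cm} with $r = \ell$, the element $\lambda'(P_n)$ is not fixed by $\Gal(L_m/L_{m-1})$ when $m$ is large. So $\lambda'$ is non-zero on $A'_{(m)}$. As $A \subset A' \subset E(L)$, we have $A'_{(m)} = A_{(m)}$, and $\lambda$ is non-zero on this module, as required.
\end{proof}

\end{document}
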